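\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\grm{{\mathfrak m}}\def\grM{{\mathfrak M}}\def\grn{{\mathfrak n}}
\def\grS{{\mathfrak S}}\def\calH{{\mathcal H}}\def\calY{{\mathcal Y}}
\def\calK{{\mathcal K}}\def\calZ{{\mathcal Z}}\def\dbZ{{\mathbb Z}}
\def\bfh{{\mathbf h}}\def\bfj{{\mathbf j}}\def\Etil{\widetilde{E}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}

\begin{document}
\title[Exceptional sets for sums of cubes]{Theta functions and slim exceptional sets:\\ the asymptotic formulae for sums of cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} We save a power over the classical minor arc estimates for the eighth and tenth moments of the cubic Weyl sum. It follows that the expected asymptotic formula for sums of six cubes fails for at most $O(N^{3/8})$ of the integers up to $N$. For four, five and seven cubes the corresponding bounds are $O(N^{8/9+\eps})$, $O(N^{11/16})$ and $O(N^\eps)$.\end{abstract}
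\maketitle

\section{Introduction}
An estimate for a slim exceptional set in Waring's problem rests on two mean values. One involves an exponential sum over the exceptional set, and the other is a moment of a Weyl sum over minor arcs. Kawada and Wooley \cite{KW} sharpened the first by a method of Davenport \cite{Dav}. In work on the asymptotic formula for sums of cubes, the second has been estimated, apart from logarithms, by the inequalities of Weyl and Hua. Our purpose is to save a power in this second mean value. We thereby reach with six cubes almost the conclusion that Kawada and Wooley obtained with seven.

Let $R_s(n)$ count the ways of writing $n$ as a sum of $s$ positive cubes. Put $e(t)=e^{2\pi it}$, $S(r,a)=\sum_{x=1}^re(ax^3/r)$ and
$$A_s(r,n)=\sum_{\substack{1\le a\le r\\ (a,r)=1}}\bigl(r^{-1}S(r,a)\bigr)^se(-an/r),\qquad \grS_s(n)=\sum_{r=1}^\infty A_s(r,n).$$
For $s\ge 4$, let $\Etil_s(N;\psi)$ be the number of positive integers $n\le N$ with
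\begin{equation}\label{1.1}
\Bigl|R_s(n)-\frac{\Gamma(4/3)^s}{\Gamma(s/3)}\grS_s(n)n^{s/3-1}\Bigr|>n^{s/3-1}\psi(n)^{-1}.
\end{equation}
Following \cite{KW}, we call $\psi$ \emph{sedately increasing} if it increases to infinity and $\psi(t)=O(t^\delta)$ for a sufficiently small $\delta>0$. Work of Vaughan \cite{V86}, combined with Bessel's inequality, gives
\begin{equation}\label{1.2}
\Etil_s(N;\psi)\ll N^{1-(s-4)/6}\psi(N)^2\quad (4\le s\le 7),
\end{equation}
with a further logarithmic saving when $s=4$ (see \cite[\S1]{KW}).

Our exponents depend on the bound $\kappa=\frac7{64}$ of Kim and Sarnak \cite{Kim} towards the Ramanujan conjecture. We put
\begin{equation}\label{1.3}
\lambda=\frac{3}{8+6\kappa}=\frac{96}{277}\quad\text{and}\quad \tau=\frac{7-16\lambda}{24}=\frac{403}{6648}<\frac1{16}.
\end{equation}

\begin{theorem}\label{thm1}
Let $\psi$ be sedately increasing. Then for each $\eps>0$,
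$$\Etil_6(N;\psi)\ll N^{(1+2\tau)/3+\eps}\psi(N)^4.$$
In particular, one has $\Etil_6(N;\psi)\ll N^{3/8}$.
\end{theorem}

Here $(1+2\tau)/3=0.3737\ldots$, whereas (\ref{1.2}) has the exponent $\frac23$. The theorem appears to be new even for the integers that have no representation at all as a sum of six positive cubes. For these, smooth Weyl sums give an exponent slightly smaller than $\frac37$ (see \cite{KW2}).

\begin{theorem}\label{thm2}
Let $\psi$ be sedately increasing. Then for each $\eps>0$, one has $\Etil_s(N;\psi)\ll N^{\omega_s+\eps}\psi(N)^2$ $(s=4,5,7)$, where
$$\omega_4=\tfrac89,\qquad \omega_5=\tfrac13(2+\tau)<\tfrac{11}{16},\qquad \omega_7=0.$$
\end{theorem}

For four cubes, (\ref{1.2}) saves no power of $N$. For five it has the exponent $\frac56$, and the exponent obtained in \cite{KW2} for the unrepresented integers is slightly smaller than $\frac57$. For seven cubes, Wooley \cite{W} obtained the exponent $\frac49$, and the principal theorem of \cite{KW} reduces this to $\frac13$.

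To state the underlying mean value estimates, write $P=N^{1/3}$ and
$$f(\alpha)=\sum_{1\le x\le P}e(\alpha x^3).$$
Let $\grM$ be the set of $\alpha\in[0,1)$ with $|r\alpha-a|\le P^{-9/4}$ for some coprime $a$ and $r$ with $1\le r\le P^{3/4}$, and put $\grm=[0,1)\setminus\grM$.

\begin{theorem}\label{thm3}
For each $\eps>0$, one has
$$\int_\grm|f(\alpha)|^8\,d\alpha\ll P^{14/3+\eps}\quad\text{and}\quad\int_\grm|f(\alpha)|^{10}\,d\alpha\ll P^{6+\tau+\eps}.$$
\end{theorem}

The classical exponents are $5$ and $\frac{13}2$. If the second estimate held with $\tau=0$, then the bound $N^{1/3+\eps}$ of \cite{KW} would hold for six cubes. We have not been able to prove this. Under the Ramanujan conjecture our argument runs with $\kappa=0$, and gives $\tau=\frac1{24}$.

The proof begins by differencing $f$ along progressions whose moduli are primes $h$ of size about $P^{1/3}$. The differences then have the shape $6hq$, and we group the terms according to the \emph{complementary} factor $q$. Each group is a short sum of theta functions that depends on $\alpha$ only through $q\alpha$. This remains true after its small values are discarded, so the large values belonging to different $q$ are almost orthogonal (\S2). We show in two ways that these large values are rare, using Hecke operators in \S3, and Kloosterman's refinement with a spacing estimate in \S4. The theorems are deduced in \S\S5 and 6.

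The closest earlier argument known to us is that of Ding, Li, Liu, Sun and Zhao \cite[\S4]{DLLSZ} on eight cubes of primes. They too apply Cauchy's inequality over residue classes to give a difference a prime factor, and they estimate a fourth moment of a differenced cubic sum by spectral theory, in a setting with diminishing ranges. Large values of Weyl sums on the fibres of dilations are central to the work of Chow and Dietmann \cite{CD}. Lemma \ref{lem31} below is a form of the spectral large sieve of Deshouillers and Iwaniec \cite{DI}, with a fixed factor removed by Hecke relations, as for example in \cite{ABL}. Triple correlations like those in Lemma \ref{lem42} were studied by Technau and Walker \cite{TW}.

A statement containing $\eps$ is asserted for every $\eps>0$, and implicit constants may depend on $\eps$ and $\psi$. We take $N$ to be large, and write $\|t\|$ for the distance from the real number $t$ to the nearest integer. By Hua's lemma we mean the bounds $P^{2+\eps}$ and $P^{5+\eps}$ for the complete fourth and eighth moments of $f$ (see \cite[Lemma 2.5]{V97}).

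\section{Differencing along progressions}
In \S\S2--4, let $M$ be a parameter with $P^{1/4}\le M\le P^\lambda$, and put
$$Q=P/M,\qquad R=PM^{1/2},\qquad \sigma=(MP)^{1/2}.$$
Then $QR^2=P^3$, and since $\lambda<\frac25$ we have $M^3\le R\le P^{6/5}$. Let $\calH$ be the set of primes $h\equiv1\pmod 4$ with $M<h\le 1.1M$. The letter $q$ always denotes a natural number not exceeding $Q$. Write $z=\theta+iy$, and define
$$\Theta(z)=\sum_{x\in\dbZ}e(x^2z),\qquad G(z,\phi)=\sum_{h\in\calH}\Theta(hz)e(\phi h^3+\gamma h),$$
and $G_q(z)=G(z,3q^2\theta)$. All estimates will be uniform in the real parameter $\gamma$. We put $\calY=[R^{-2},2R^{-2}]$ and
$$\langle F\rangle=R^2\int_\calY\int_0^1F(\theta+iy)\,d\theta\,dy.$$

In place of a dissection of the variable $\theta$ into arcs, we use the weight
$$w(\theta)=R/\rho(\theta),\quad\text{where}\quad\rho(\theta)=\min_{r\in\mathbb N}\,(r+R^2\|r\theta\|).$$
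Dirichlet's theorem shows that $\rho(\theta)\le2R$, so that $w(\theta)\ge\frac12$. Given $V$ with $1\le V\le P^2$, put
$$\Psi_q(z)=\max\{0,|G_q(z)|-Vw(\theta)\},\qquad\Omega_j=\sup_\gamma\sum_{q\le Q}\langle\Psi_q^j\rangle\quad(j=1,2).$$
Finally, let $\grn$ be the set of $\alpha\in[0,1)$ such that $r+P^3\|r\alpha\|>P^{6/5}$ for every natural number $r$. Note that $\grn\subseteq\grm$.

\begin{lemma}\label{lem21}
There is a function $U$ with $\int_0^1|U(\alpha)|^2\,d\alpha\ll P^\eps\Omega_2+1$ such that, for all $\alpha\in\grn$,
$$|f(\alpha)|^2\ll P^\eps\bigl(MP+QV+\Omega_1+|U(\alpha)|\bigr).$$
\end{lemma}

\begin{proof}
Let $h\in\calH$ and $y\in\calY$, so that $hy\asymp P^{-2}$, and put
$$f_h(\beta)=\sum_{x\in\dbZ}e^{-\pi hyx^2}e(\alpha x^3+\beta x).$$
By orthogonality and partial summation,
\begin{equation}\label{2.1}
f(\alpha)=\int_0^1f_h(\beta)\sum_{1\le x\le P}e^{\pi hyx^2}e(-\beta x)\,d\beta\ll\int_0^1|f_h(\beta)|\min\{P,\|\beta\|^{-1}\}\,d\beta.
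\end{equation}
Let $\Phi(\beta)=\sum_k\varpi(k)e(k\beta)$ be the sum of the Fej\'er kernels of orders $1,2,4,\ldots$ not exceeding $P$. Then $\Phi(\beta)\gg\min\{P,\|\beta\|^{-1}\}$. The function $\varpi$ is even and $O(\log P)$, is non-increasing for $k\ge0$, and vanishes for $k\ge P$. By Schwarz's inequality we have $|f(\alpha)|^2\ll hB_h\log P$, where
\begin{align*}
B_h&=\frac1{6h}\sum_{b=1}^{6h}\int_0^1\Phi(\beta)\Bigl|f_h\Bigl(\beta+\frac b{6h}\Bigr)\Bigr|^2\,d\beta\\
&=\sum_{x_1\equiv x_2\ (\mathrm{mod}\ 6h)}\varpi(x_1-x_2)e^{-\pi hy(x_1^2+x_2^2)}e(\alpha(x_1^3-x_2^3)).
\end{align*}
When $x_1>x_2$, write $x_1=x+3hq$ and $x_2=x-3hq$. Then $x_1^3-x_2^3=18hqx^2+54h^3q^3$, and so
$$B_h=2\,\mathrm{Re}\sum_{q\le Q}\varpi(6hq)e^{-18\pi yh^3q^2}\Theta(h(18q\alpha+iy))e(54\alpha q^3h^3)+O(P\log P).$$

We sum over $h\in\calH$, noting that $\sum h^{-1}\gg1/\log P$. For each $q$ the factor $\varpi(6hq)e^{-18\pi yh^3q^2}$ is monotone in $h$. It may therefore be removed as in (\ref{2.1}), at the cost of an integral over $\gamma\in[0,1]$ with weight $(\log P)\min\{M,\|\gamma\|^{-1}\}$. On averaging over $y$, we obtain
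\begin{equation}\label{2.2}
|f(\alpha)|^2\ll P^\eps\Bigl(MP+V\sum_{q\le Q}w(18q\alpha)+\sum_{q\le Q}u_q(18q\alpha)\Bigr).
\end{equation}
Here $u_q(\theta)$ is the mean of $\Psi_q(\theta+iy)$ with respect to the uniform measure on $y\in\calY$ and a probability measure on $\gamma$ that is independent of $q$ and $\alpha$.

Suppose that $\alpha\in\grn$ and $1\le X\le4R$. If $\rho(18q\alpha)\le X$, then $q$ divides a natural number $n=18qr$ with $n+P^3\|n\alpha\|\le18QX$. The lattice of points $(n,P^3(n\alpha-b))$, with $n,b\in\dbZ$, has determinant $P^3$ and first minimum $\gg P^{6/5}$. The number of such $n$ is thus
$$\ll QXP^{-6/5}+(QX)^2P^{-3}\ll QX/R.$$
The divisor bound and a dyadic dissection now give $\sum_qw(18q\alpha)\ll P^\eps Q$.

The last sum in (\ref{2.2}) is at most $\Omega_1+U(\alpha)$, where
$$U(\alpha)=\sum_{q\le Q}\bigl(u_q(18q\alpha)-\widehat u_q(0)\bigr).$$
Each $u_q$ has period $1$ and is Lipschitz with constant $P^{O(1)}$. For a suitable absolute constant $A$, its Fourier series may therefore be truncated to $|m|\le P^A$ with an error of $L^2$-norm $O(1/Q)$. A non-zero integer has $O(P^\eps)$ representations as $18qm$ with $|m|\le P^A$. By Parseval's identity and Cauchy's inequality, it follows that
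$$\int_0^1|U(\alpha)|^2\,d\alpha\ll1+P^\eps\sum_{q\le Q}\int_0^1u_q(\theta)^2\,d\theta\le1+P^\eps\Omega_2.$$
This completes the proof.
\end{proof}

\section{A fourth moment via Hecke operators}
Let $\chi$ be a real, even, non-principal character modulo $W$. Consider a bounded continuous function $F$ on the upper half-plane $\mathbb H$ that satisfies $F(gz)=\chi(d)F(z)$ for all $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_0(W)$. Write $\|F\|_2$ for its norm with respect to the hyperbolic \emph{probability} measure on $\Gamma_0(W)\backslash\mathbb H$, and put
$$c_m(y)=\int_0^1F(\theta+iy)e(-m\theta)\,d\theta.$$

\begin{lemma}\label{lem31}
When $(n,W)=1$ and $Y>0$, one has
$$\frac1Y\int_Y^{2Y}\sum_{m\in\dbZ}|c_{mn}(y)|^2\,dy\ll(nW)^\eps n^{2\kappa}(n^{-1}+WY)\|F\|_2^2.$$
\end{lemma}

\begin{proof}
An orbit of $\Gamma_0(W)$ has $O(1+(WY)^{-1})$ points with $0\le\theta<1$ and $y\ge Y$ (see \cite[Lemma 2.10]{Iw}), and the quotient has area $O(W^{1+\eps})$. Hence
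\begin{equation}\label{3.1}
\frac1Y\int_Y^{2Y}\int_0^1|F(\theta+iy)|^2\,d\theta\,dy\ll W^\eps(1+WY)\|F\|_2^2.
\end{equation}
Put $L_nF(z)=\sum_{b=1}^nF((z+b)/n)$. The Hecke operators are given by
$$T_nF(z)=n^{-1/2}\sum_{ad=n}\chi(a)(L_dF)(az).$$
Since $\chi$ is non-principal, the ambient $L^2$-space decomposes into Maass cusp forms and unitary Eisenstein series, with no residual spectrum (see \cite[\S\S4 and 6]{DFI}). For $(n,W)=1$ the operator $T_n$ is normal. Its eigenvalues are $O(n^{\kappa+\eps})$ on the cusp forms, by \cite[Appendix 2]{Kim}, and $O(n^\eps)$ on the Eisenstein series. Thus $\|T_nF\|_2\ll n^{\kappa+\eps}\|F\|_2$, uniformly in $W$.

M\"obius inversion gives
$$L_nF(z)=\sum_{ad=n}\mu(a)\chi(a)d^{1/2}(T_dF)(az),$$
and the $m$th Fourier coefficient of $L_nF(\theta+iny)$ is $nc_{mn}(y)$. We use Parseval's identity, and apply (\ref{3.1}) to $T_dF$ with $anY$ in place of $Y$. The expression to be estimated is then
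$$\ll(nW)^\eps n^{-2}\sum_{ad=n}d^{1+2\kappa}(1+anWY)\|F\|_2^2,$$
and the lemma follows.
\end{proof}

\begin{lemma}\label{lem32}
One has $\sum_{q\le Q}\langle w^{-2}|G_q|^4\rangle\ll P^\eps Q\sigma^4$. Consequently,
$$\Omega_j\ll P^\eps Q\sigma^4V^{j-4}\quad(j=1,2).$$
\end{lemma}

\begin{proof}
The second assertion follows from the first, since $\Psi_q^j\le|G_q|^4(Vw)^{j-4}$.

Let $\Upsilon(z)$ be the maximum of $\mathrm{Im}(gz)$ over $g\in SL_2(\dbZ)$. Then $\Upsilon(z)\gg1$, and $\Upsilon(z)\asymp w(\theta)^2$ when $y\in\calY$. For $\bfh\in\calH^4$, put $D=h_1^3+h_2^3-h_3^3-h_4^3$ and
$$F(z)=y\,\Upsilon(z)^{-1}\Theta(h_1z)\Theta(h_2z)\overline{\Theta(h_3z)\Theta(h_4z)}.$$
On expanding the fourth power, we find that
\begin{equation}\label{3.2}
\sum_{q\le Q}\langle w^{-2}|G_q|^4\rangle\ll\sum_\bfh\Sigma(\bfh),\quad\text{where}\quad\Sigma(\bfh)=R^4\int_\calY\sum_{q\le Q}|c_{-3Dq^2}(y)|\,dy.
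\end{equation}
The divisor bound for sums of two squares gives $\int_0^1|\Theta(hz)|^4\,d\theta\ll P^{2+\eps}$ for $y\in\calY$, so that $\Sigma(\bfh)\ll QP^{2+\eps}$. This suffices for the $O(M^{2+\eps})$ quadruples that have $D=0$ or at most two distinct entries. We exclude these from now on. Thus no prime occurs more than twice in $\bfh$, and at least two occur exactly once.

Put $W=4\,\mathrm{lcm}(h_1,\dots,h_4)$. On $\Gamma_0(4)$ the function $\Theta$ has the automorphy factor $(\frac cd)\epsilon_d^{-1}(cz+d)^{1/2}$, with $\epsilon_d\in\{1,i\}$ (see \cite{Sh}). On $\Gamma_0(4h)$ the function $\Theta(hz)$ therefore has the same factor multiplied by $(\frac hd)=(\frac dh)$. So $F$ transforms under $\Gamma_0(W)$ with the character $\chi(d)=(\frac d{h_1h_2h_3h_4})$, which is even and non-principal.

We next estimate $\|F\|_2$. Since $\Theta$ is holomorphic at the cusps, one has $|\Theta(z)|^4\ll\Upsilon(z)/y$ throughout $\mathbb H$. Hence
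\begin{equation}\label{3.3}
|F(z)|^2\ll M^{-2}\Upsilon(z)^{-2}\prod_{i=1}^4\Upsilon(h_iz)^{1/2}.
\end{equation}
In particular $F$ is bounded, because $\Upsilon(hz)\le h\Upsilon(z)$. The lattice $\Lambda=y^{-1/2}(\dbZ+\dbZ z)$ has determinant $1$ and first minimum $\Upsilon(z)^{-1/2}$. For $g\in SL_2(\dbZ)$ one has $\Upsilon(h\cdot gz)=h|v|^{-2}$, where $v$ is a shortest non-zero vector of the sublattice of index $h$ containing $y^{-1/2}(cz+d)$. As $g$ runs over $\Gamma_0(W)\backslash SL_2(\dbZ)$, this sublattice is uniformly distributed among the $h+1$ possibilities, independently for the distinct primes $h$ in $\bfh$. A vector outside $h\Lambda$ lies in just one of these sublattices. The mean of $\Upsilon(h\cdot gz)$ is therefore at most
$$\Upsilon(z)+\sum_{\substack{v\in\Lambda\\0<|v|^2\le2h}}|v|^{-2}\ll\Upsilon(z)\log h.$$
Each distinct factor $\Upsilon(hz)$ has exponent at most $1$ in (\ref{3.3}). By H\"older's inequality, we conclude that $\|F\|_2\ll M^{\eps-1}$.

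Let $n=n(\bfh)$ be the largest divisor of $|D|$ coprime to $W$, and note that $|D|<M^3$. The integers $-3Dq^2$ are distinct multiples of $n$. Cauchy's inequality and Lemma \ref{lem31} thus give
\begin{equation}\label{3.4}
\Sigma(\bfh)\ll P^{2+\eps}Q^{1/2}\bigl(n^{\kappa-1/2}+M^{2+3\kappa}R^{-1}\bigr).
\end{equation}
The definition of $\lambda$ ensures that $M^{4+3\kappa}\le P^{3/2}=RQ^{1/2}$. The second term of (\ref{3.4}) therefore contributes $O(P^{2+\eps}QM^2)$ to (\ref{3.2}), as required.

For the first term, we claim that
\begin{equation}\label{3.5}
\mathrm{card}\{\bfh:n(\bfh)\le X\}\ll M^\eps\min\{M^3+MX,\,M^2X\}\quad(1\le X\le M^3).
\end{equation}
If some $h_i$ divides $D$, choose an entry $h_j\ne h_i$ that occurs once. The other entries determine $h_j^3$ modulo $h_i$, so there are $O(M^3)$ such quadruples. Otherwise $|D|=2^an$. Given $a,h_1,h_2,h_3$, the odd number $h_4$ then lies in a single class modulo $2^a$, and in an interval of length $O(2^aXM^{-2})$. This proves the first bound in (\ref{3.5}).

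For the second, observe that $D=\pm2^anu$, where $u$ is a monomial of degree at most two in the $h_i$. Fix the sign, $a$, $n$, the monomial, and two entries that include those occurring in $u$. The sum or difference of the cubes of the other two entries is then prescribed. When it is non-zero there are $O(M^\eps)$ choices for them. When it is zero there are $O(M)$ choices, but then the two fixed entries satisfy a non-trivial cubic equation, which has $O(M)$ solutions. So each $n$ arises $O(M^{2+\eps})$ times, and (\ref{3.5}) follows.

We use the second bound of (\ref{3.5}) for $X\le M$, and the first for $X>M$. This gives $\sum_\bfh n^{\kappa-1/2}\ll M^{5/2+3\kappa+\eps}$. Since $\lambda(2+6\kappa)<1$, we have $M^{1/2+3\kappa}\le Q^{1/2}$. The first term of (\ref{3.4}) therefore also contributes $O(P^{2+\eps}QM^2)$ to (\ref{3.2}).
\end{proof}

\section{An eighth moment and a spacing problem}
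For the largest values of $f$ we need a higher moment. We first let $\phi$ vary independently of $\theta$.

\begin{lemma}\label{lem41}
For $y\in\calY$, one has
$$\int_0^1\int_0^1w(\theta)^{-4}|G(z,\phi)|^8\,d\theta\,d\phi\ll P^\eps\sigma^8.$$
\end{lemma}

\begin{proof}
Write $\theta=a/r+\beta$, with $(a,r)=1$ and $\rho(\theta)=r(1+R^2|\beta|)\le2R$. Put $S_r(b,j)=\sum_{x=1}^re((bx^2+jx)/r)$. Poisson summation gives
$$\Theta(hz)=r^{-1}\sum_{j\in\dbZ}S_r(ah,j)\int_{-\infty}^\infty e\bigl(h(\beta+iy)t^2-jt/r\bigr)\,dt.$$
The integral has absolute value
$$(2h|\beta+iy|)^{-1/2}\exp\Bigl(-\frac{\pi j^2y}{2hr^2|\beta+iy|^2}\Bigr).$$
Since $r|\beta+iy|\asymp(wR)^{-1}$, it follows that
\begin{equation}\label{4.1}
w^{-1/2}\Theta(hz)=P^{1/2}M^{-1/4}\sum_{j\in\dbZ}r^{-1/2}S_r(ah,j)\xi_{h,j},
\end{equation}
where $\xi_{h,j}\ll\exp(-cj^2/M)$ for an absolute constant $c>0$. The coefficients $\xi_{h,j}$ depend on $r$, $\beta$ and $y$, but not on $a$. We may truncate the sum to $|j|\le J=M^{1/2}\log P$ with a negligible error.

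If $h\mid r$, then $S_r(ah,j)$ is $O((hr)^{1/2})$ and vanishes unless $h\mid j$, so that (\ref{4.1}) is $O(\sigma)$. There are $O(1)$ such primes $h$, and we discard them. By positivity, we may then extend the integral of the eighth power of the remaining sum to all triples $(r,a,\beta)$ with $1\le a\le r$, $(a,r)=1$ and $r(1+R^2|\beta|)\le2R$. In this range $|\beta|\le2/(rR)$. Expanding, and integrating over $\phi$, we see that the integral in the lemma is
\begin{equation}\label{4.2}
\ll\sigma^8+P^4M^{-2}\sum_{\bfh,\bfj}\ \sum_{\substack{r\le2R\\(r,h_1\cdots h_8)=1}}\frac{|C_r|}{rR},
\end{equation}
where
$$C_r=r^{-4}\sum_{\substack{1\le a\le r\\(a,r)=1}}\prod_{i=1}^8S_r(\pm ah_i,\pm j_i).$$
Here the sign is $+$ for $i\le4$ and $-$ otherwise, and the outer sum is over $h_i\in\calH$ and $|j_i|\le J$ with $\sum\pm h_i^3=0$. By Hua's lemma there are $O(M^{5+\eps})$ choices for $\bfh$.

Put $B=h_1\cdots h_8\sum\pm j_i^2/h_i$, and write $r=2^ul$ with $l$ odd. When $(b,l)=1$, one has
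$$S_l(b,j)=\Bigl(\frac bl\Bigr)S_l(1,0)e(-\overline{4b}j^2/l),$$
the bar denoting an inverse modulo $l$. We factorise the Gauss sums, and use the bound $O(2^{u/2})$ for the factors modulo $2^u$. The eight symbols $(\frac al)$ cancel, and the sum over $a$ modulo $l$ is a Ramanujan sum. Thus $C_r\ll2^u(l,B)$. The sum over $r$ in (\ref{4.2}) is therefore $O(P^\eps/R)$ when $B\ne0$, and $O(1)$ when $B=0$. Since $M^3\le R$, the terms with $B\ne0$ contribute
$$\ll P^{4+\eps}M^3J^8R^{-1}\ll P^\eps\sigma^8.$$

It remains to show that $B=0$ for only $O(M^{6+\eps})$ pairs $(\bfh,\bfj)$. Suppose that $\bfh$ has $t$ distinct entries. If $B=0$, then each of these entries $h$ divides $\sum_{h_i=h}\pm j_i^2$. As $2J<h$, there are $O(J^{8-t})$ choices for $\bfj$. The number of choices for $\bfh$ is $O(M^t)$ when $t\le4$. It is $O(M^4)$ when $t=5$, because some entry then occurs once and is determined by the others. It is $O(M^{5+\eps})$ when $t\ge6$. In each case the product is $O(M^{6+\eps})$.
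\end{proof}

To return to the points $\phi=3q^2\theta$, we must know that they seldom cluster.

\begin{lemma}\label{lem42}
Suppose that $M\le P^{4/13}$. Then, summing over triples of distinct natural numbers $q_1,q_2,q_3\le Q$, one has
$$\sum\mathrm{meas}\bigl\{\theta\in[0,1):\|3\theta(q_1^2-q_i^2)\|\le M^{-3}\ (i=2,3)\bigr\}\ll P^\eps Q^3M^{-6}.$$
\end{lemma}

\begin{proof}
Write $q_1^2-q_2^2=dv$ and $q_1^2-q_3^2=du$, with $d\ge1$ and $(u,v)=1$. By symmetry we may suppose that $|u|\le|v|$. The conditions place $3d\theta$ within $M^{-3}|v|^{-1}$ of a fraction $b/v$ with $\|ub/v\|\le2M^{-3}$. The measure is therefore $O(M^{-6}+M^{-3}|v|^{-1})$. Since $M^3\le Q^{4/3}$, it suffices to show that $\sum|v|^{-1}\ll Q^{5/3+\eps}$.

Given $u$, $v$ and $q_1$, we have $uq_2^2-vq_3^2=(u-v)q_1^2\ne0$. This equation has $O(Q^\eps)$ solutions with $q_2,q_3\le Q$ (see \cite[Lemma 3.5]{VW}). The triples with $|v|\le Q^{2/3}$ thus contribute $O(Q^{5/3+\eps})$.

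For the other triples, fix $q_1$, $q_2$ and one of the $O(Q^\eps)$ choices for $d$. One has $d=d_1d_2$ with $d_1\mid q_1-q_3$ and $d_2\mid q_1+q_3$. As $d\le Q^2$, this leaves $O(Q^{1+\eps}d^{-1/2})$ choices for $q_3$. Moreover $d^{-1/2}|v|^{-1}\le Q^{-1/3}|q_1^2-q_2^2|^{-1/2}$. These triples therefore contribute
$$\ll Q^{2/3+\eps}\sum_{q_1\ne q_2}|q_1^2-q_2^2|^{-1/2}\ll Q^{5/3+\eps},$$
as required.
\end{proof}

\begin{lemma}\label{lem43}
Suppose that $M\le P^{4/13}$. Then
$$\Omega_2\ll P^\eps V^2\bigl(M^3(\sigma/V)^8+Q(\sigma/V)^{16/3}\bigr).$$
\end{lemma}

\begin{proof}
Divide $[0,1)$ into $\lceil M^3\rceil$ equal intervals $I$, and put
$$G^I(z)=\sup_{\phi\in I}|G(z,\phi)|,\qquad\Xi_I=\max\{0,G^I-Vw\}.$$
Since $G^4$ is a trigonometric polynomial in $\phi$ of degree $O(M^3)$, the large sieve inequality gives $\sum_I(G^I)^8\ll M^3\int_0^1|G|^8\,d\phi$. For $t=2,3$ one has $\Xi_I^t\ll V^{t-8}w^{-4}(G^I)^8$. Hence, by Lemma \ref{lem41},
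\begin{equation}\label{4.3}
\sum_I\langle\Xi_I^t\rangle\ll P^\eps M^3V^t(\sigma/V)^8.
\end{equation}
Let $m_I(\theta)$ count the $q\le Q$ for which $3q^2\theta$ lies in $I$ modulo $1$, and put $m_I^*=m_I(m_I-1)(m_I-2)$. Then $m_I\le2+(m_I^*)^{1/3}$, and H\"older's inequality yields
$$\sum_{q\le Q}\langle\Psi_q^2\rangle\le\sum_I\langle m_I\Xi_I^2\rangle\le2\sum_I\langle\Xi_I^2\rangle+\Bigl(\sum_I\langle m_I^*\rangle\Bigr)^{1/3}\Bigl(\sum_I\langle\Xi_I^3\rangle\Bigr)^{2/3}.$$
Lemma \ref{lem42} shows that $\sum_I\langle m_I^*\rangle\ll P^\eps Q^3M^{-6}$, and the conclusion follows from (\ref{4.3}).
\end{proof}

\section{Moments on the minor arcs}
We now prove Theorem \ref{thm3}. Fix a small number $\eta>0$, on which implicit constants may depend. Let $\ell(K)$ be the measure of the set of $\alpha\in\grn$ with $|f(\alpha)|^2>KP^{1+\eta}$.

\begin{lemma}\label{lem51}
When $P^{1/3}\le K\le P$, one has
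$$\ell(K)\ll P^{1+\eps}K^{-4}(K^{-1}+P^{-\lambda})\quad\text{and}\quad\ell(K)\ll P^{1+\tau+\eps}K^{-5}.$$
\end{lemma}

\begin{proof}
Suppose that $P^{1/4}\le M\le\min\{K,P^\lambda\}$ and $K^2M\ge P$, and take $V=KM$. Then $V\ge\sigma$ and $MP\le QV=KP$, so Lemma \ref{lem32} gives $\Omega_1\ll KP^{1+\eps}$. By Lemma \ref{lem21}, we have $|U(\alpha)|\ge KP$ on the set in question. Hence
\begin{equation}\label{5.1}
\ell(K)\ll P^\eps(KP)^{-2}(\Omega_2+1).
\end{equation}
With $M=\min\{K,P^\lambda\}$, Lemma \ref{lem32} gives $\Omega_2\ll QP^{2+\eps}K^{-2}$. Thus $\ell(K)\ll P^\eps QK^{-4}$, which is the first bound.

Put $K_0=P^{\lambda+\tau}$. When $K\le K_0$, the second bound follows from the first. When $K>K_0$, we take $M=K_0P^{-1/8}=P^{0.282\ldots}$. This choice satisfies the conditions above and the hypothesis of Lemma \ref{lem43}. Since $(\sigma/V)^2=P/(K^2M)$, we deduce from (\ref{5.1}) that
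$$K^5\ell(K)\ll P^\eps\bigl(MP^2K^{-3}+(P/M)^{5/3}K^{-1/3}+P\bigr)\ll P^\eps\bigl(P^{15/8}K_0^{-2}+P\bigr).$$
By (\ref{1.3}) we have $\frac{15}8-2\lambda-2\tau=1+\tau$, and the proof is complete.
\end{proof}

Outside $\grn$ we use the classical approximation to $f$. For $(a,r)=1$, put
$$f^*(\alpha;r,a)=r^{-1}S(r,a)\int_0^Pe((\alpha-a/r)t^3)\,dt,\qquad X=r+P^3|r\alpha-a|.$$
Theorems 4.1 and 4.2 and Lemma 4.9 of \cite{V97}, with the usual bound for the integral, show that
\begin{equation}\label{5.2}
f-f^*\ll X^{1/2+\eps},\qquad f^*\ll PX^{-1/3},\qquad\sum_{r\le P^{6/5}}\sum_{\substack{1\le a\le r\\(a,r)=1}}\int_{-\infty}^\infty|f^*|^4\,d\alpha\ll P^{1+\eps}.
\end{equation}

Let $t=8$ or $10$. By Hua's lemma, the points with $|f(\alpha)|^2\le P^{4/3+\eta}$ contribute $O(P^{2(t-1)/3+4\eta})$ to the $t$th moment. If $\alpha\in\grm\setminus\grn$, then there are $a$ and $r$ with $P^{3/4}<X\le P^{6/5}$. If also $|f(\alpha)|>P^{2/3}$, then (\ref{5.2}) gives $f\ll|f^*|\ll P^{3/4}$. These points contribute $O(P^{1+3(t-4)/4+\eps})$, which is smaller.

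We dissect the remaining points dyadically according to the size of $f$, and obtain
$$\int_\grm|f(\alpha)|^t\,d\alpha\ll P^{6\eta}\Bigl(P^{2(t-1)/3}+\sup_{P^{1/3}\le K\le P}(KP)^{t/2}\ell(K)\Bigr).$$
Since $\lambda>\frac13$, Lemma \ref{lem51} shows that the supremum is $O(P^{14/3+\eps})$ when $t=8$, and $O(P^{6+\tau+\eps})$ when $t=10$. As $\eta$ is arbitrary, Theorem \ref{thm3} follows.

We record one further consequence. Let $\grm_0$ be the set of $\alpha\in\grm$ with $|f(\alpha)|^2\le P^{1+\lambda}$. On this set only values $K\le P^\lambda$ arise, and the first bound of Lemma \ref{lem51} gives
\begin{equation}\label{5.3}
\int_{\grm_0}|f(\alpha)|^{10}\,d\alpha\ll P^{6+\eps}.
\end{equation}

\section{The exceptional sets}
Suppose that $4\le s\le7$ and $N/2<n\le N$. The usual major arc analysis gives
\begin{equation}\label{6.1}
\int_\grM f(\alpha)^se(-n\alpha)\,d\alpha=\frac{\Gamma(4/3)^s}{\Gamma(s/3)}\grS_s(n)n^{s/3-1}+O(P^{s-13/4+\eps}).
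\end{equation}
Indeed, $\grM$ has measure $O(P^{-3/2})$, so (\ref{5.2}) and H\"older's inequality allow us to replace $f$ by $f^*$ within this error. For each $r$, completing the singular integral costs $O(P^{s-13/4}r^{1/3}|A_s(r,n)|)$. These errors, and the tail of the singular series, are controlled by the estimate $\sum_{r\le Y}r^{1/3}|A_s(r,n)|\ll(nY)^\eps$ of \cite[Lemma 4.8]{V97}.

Let $\calZ$ be the set of $n\in(N/2,N]$ satisfying (\ref{1.1}), and let $Z$ be its cardinality. Since $\psi$ is sedately increasing, (\ref{6.1}) implies that
\begin{equation}\label{6.2}
\Bigl|\int_\grm f(\alpha)^se(-n\alpha)\,d\alpha\Bigr|\gg P^{s-3}\psi(N)^{-1}\quad(n\in\calZ).
\end{equation}
Bessel's inequality gives $Z\ll\psi(N)^2P^{6-2s}\int_\grm|f|^{2s}\,d\alpha$. By Theorem \ref{thm3}, we have $Z\ll P^{8/3+\eps}\psi(N)^2$ when $s=4$, and $Z\ll P^{2+\tau+\eps}\psi(N)^2$ when $s=5$.

For larger $s$ we follow \cite{KW} and \cite{W}. By (\ref{6.2}), there are complex numbers $\zeta_n$ of modulus one such that the sum $\calK(\alpha)=\sum_{n\in\calZ}\zeta_ne(n\alpha)$ satisfies
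\begin{equation}\label{6.3}
ZP^{s-3}\psi(N)^{-1}\ll\int_\grm|f(\alpha)^s\calK(\alpha)|\,d\alpha.
\end{equation}
Lemma 2.1 of \cite{KW}, which comes from Davenport's method, states that
$$\int_0^1|f(\alpha)\calK(\alpha)|^2\,d\alpha\ll PZ+P^{1/2+\eps}Z^{3/2}.$$
When $s=6$, Schwarz's inequality and Theorem \ref{thm3} therefore lead from (\ref{6.3}) to
$$Z^2\psi(N)^{-2}\ll P^{\tau+\eps}(PZ+P^{1/2}Z^{3/2}).$$
Hence $Z\ll P^{1+2\tau+\eps}\psi(N)^4$.

Finally, let $s=7$. By Theorem \ref{thm3},
$$\int_{\grm\setminus\grm_0}|f(\alpha)^7\calK(\alpha)|\,d\alpha\ll ZP^{14/3-(1+\lambda)/2+\eps}=ZP^{4-(3\lambda-1)/6+\eps}.$$
Since $\lambda>\frac13$, we may replace $\grm$ by $\grm_0$ in (\ref{6.3}). When $0<|m|\le N$, the equation $x_1^3+x_2^3-x_3^3-x_4^3=m$ has $O(P^{11/6+\eps})$ solutions with $1\le x_i\le P$ (see \cite[Lemma 2.1]{Par}, which is based on work of Hooley \cite{Hoo}). With Hua's lemma, this gives
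$$\int_0^1|f(\alpha)^4\calK(\alpha)^2|\,d\alpha\ll P^\eps(P^2Z+P^{11/6}Z^2).$$
By Schwarz's inequality and (\ref{5.3}), we obtain
$$Z\psi(N)^{-1}\ll P^\eps(Z^{1/2}+P^{-1/12}Z).$$
The last term may be absorbed on the left, and so $Z\ll P^\eps\psi(N)^2$.

Theorems \ref{thm1} and \ref{thm2} follow on recalling that $P=N^{1/3}$ and summing these bounds over dyadic intervals.

\end{document}
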